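\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\TT}{\mathbb T}
\newcommand{\V}{\mathbb V}\newcommand{\PP}{\mathsf P}\newcommand{\QQ}{\mathsf Q}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\cc}{\mathfrak c}
\newcommand{\I}{\mathfrak I}\newcommand{\m}{\mathfrak m}\newcommand{\p}{\mathfrak p}
\newcommand{\cg}{\check{\mathfrak g}}\newcommand{\cG}{\check G}\newcommand{\cW}{\check W}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}\newcommand{\N}{\mathcal N}\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}\newcommand{\Sg}{\mathcal S}\newcommand{\one}{\mathbf 1}
\newcommand{\sph}{{\mathrm{sph}}}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Coh}{Coh}
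\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tor}{Tor}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Langlands duality for supercurrents and Macdonald polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Macdonald pairing of a simple Lie algebra $\g$ is the Euler form on bigraded
modules over the Lie superalgebra $\g\otimes\C[z,\xi]$. We prove that the derived
category of these modules is equivalent to the derived category of equivariant
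coherent sheaves on the universal affine Springer fibre of the Langlands dual group.
The filtration by highest weights becomes the filtration by supports, and Macdonald
polynomials become torus fixed points. This is the classical limit of the Langlands
duality between Kazhdan--Lusztig and Whittaker categories. It is also a counterpart,
for every reduced root system, of the Bridgeland--King--Reid--Haiman equivalence.
We prove the Iwahori version as well.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $G$ be a simply connected almost simple complex group with Lie algebra $\g$,
weight lattice $\PP$ and Weyl group $W$. Let $s_\lambda$ be the character of the
irreducible module $L(\lambda)$. The Macdonald polynomial $P_\lambda$ equals
$s_\lambda$ plus lower terms, and it is orthogonal to all $s_\mu$ with $\mu<\lambda$
under the Macdonald pairing. Khoroshkin \cite{Kh}, following Feigin and
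Fishel--Grojnowski--Teleman \cite{FGT}, viewed this pairing as the Euler form for the
Lie superalgebra $\g[z,\xi]$, where $z$ is even and $\xi$ is odd. He lifted the
orthogonalization to the derived category, using functors adjoint to the inclusions of
the subcategories with bounded weights. He left the description of these functors open.

For $\mathfrak{gl}_\infty$ the whole category has a geometric model. Schur--Weyl and
Koszul dualities turn polynomial modules of degree $n$ into $S_n$-equivariant sheaves
on $\C^{2n}$. By \cite{BKR,Ha} these are derived equivalent to sheaves on the Hilbert
scheme of points in the plane, whose fixed points give Macdonald polynomials.
The obvious candidate in other types, a crepant resolution of $(\h\oplus\h^*)/W$,
does not exist in general.

Our purpose is to give a model in all types. Let $\cG$ be the Langlands dual group,
$O=\C[[z]]$ and $K=\C((z))$. Let $\cc=\h/W$, and let $\kappa:\cc\to\cg$ be the Kostant
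section. The \emph{universal affine Springer fibre} is the ind-scheme
$$
\X^\sph=\{(a,g)\in\cc_O\times\cG_K/\cG_O\ :\ g^{-1}\cdot\kappa(a)\in\cg_O\}.
$$
A two-dimensional torus $\TT$ acts on it by loop rotation and dilation. The Schubert
varieties cut out closed subsets $\X^\sph_{\le\lambda}$, indexed by dominant weights
of $G$. Let $\mathcal D$ be the bounded derived category of finite-dimensional
bigraded $\g[z,\xi]$-modules, and let $\mathcal D_{\le\lambda}$ be generated by the
shifts of the $L(\mu)$ with $\mu\le\lambda$.

\begin{theorem*}[Theorem~\ref{thm:sph}]
There are equivalences
$$
\mathcal D\ \simeq\ D^b\Coh^{G_O\rtimes\TT}(\g_O)\ \xrightarrow[\ \sim\ ]{\Phi}\
D^b\Coh^{\TT}(\X^\sph),
$$
the first of which is Koszul duality. They identify $\mathcal D_{\le\lambda}$ with the
complexes supported on $\X^\sph_{\le\lambda}$. The functor $\Phi$ turns restriction
to the Kostant section of $\g_O$ into the functor of global sections.
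\end{theorem*}

In particular, the adjoint functors mentioned above become, up to graded duality and
completion, local cohomology functors. The orthogonality of Macdonald polynomials
comes from the fact that distinct points are disjoint.

\begin{corollary*}[Corollary~\ref{cor:Mac}]
The $\TT$-fixed points of $\X^\sph$ are indexed by dominant weights. The point with
index $\lambda$ corresponds to $P_\lambda$, up to an explicit scalar.
\end{corollary*}

We deduce the theorem from its Iwahori version, Theorem~\ref{thm:Iw}. That version
also shows that twisting by a character on the side of $G$ becomes a Hecke
modification on the side of $\cG$.

\medskip
\noindent\textbf{A historical remark.}
The two sides of $\Phi$ are the classical limits of the Kazhdan--Lusztig category of
$G$ and of the Whittaker category of $\cG$. See \cite{FGV,CDR} for the quantum
statements, which we do not use. Bezrukavnikov, Finkelberg and Mirkovi\'c \cite{BFM}
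conjectured that the classical limits of the Satake categories of $G$ and $\cG$ are
monoidally equivalent; see \cite{CW}, and \cite{Li} for a partial result in type $A$.
Our theorem is the corresponding duality for the basic module categories. We do not
prove the monoidal conjecture, and we prove compatibility with Hecke functors only in
the direction stated above. The global analogue is Fourier--Mukai duality for Hitchin
systems; see \cite{Ar,To} for type $A$. The cells of Section~\ref{sec:cells} are local
analogues of the upward flows of \cite{HH}. Kato, Khoroshkin and Makedonskyi
\cite{KKM} constructed a double affine braid group action on supercurrent modules,
together with eigenobjects for dominant weights.

We borrow several ideas. Comparing two categories through the Kostant section goes back
to Soergel, Ginzburg and Bezrukavnikov--Finkelberg \cite{BF}. The Bott--Samelson
objects on the side of $G$ are the tilting objects of \cite{BM,MR}.
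Proposition~\ref{prop:van} is an affine version of a vanishing theorem of \cite{BR},
with a different proof. Proposition~\ref{prop:gen} uses an argument of Van den Bergh
\cite{VdB}. The final induction imitates the intertwiner recursion of Cherednik, Knop
and Sahi, and its first step is the strong Macdonald theorem \cite{FGT,Sl}.

\subsection{Outline of the paper}
Section~\ref{sec:frame} introduces the two categories and their reflection functors.
In Sections~\ref{sec:A} and~\ref{sec:B} we embed an exact subcategory of each into
modules over the arc group of the regular centralizer. On the dual side this takes a
vanishing theorem and an analysis of affine Springer fibres in codimension at most two.
The two images coincide, and this defines $\Phi$. Section~\ref{sec:main} shows that
$\Phi$ is an equivalence. Section~\ref{sec:Mac} returns to Macdonald polynomials.

\section{Framework}\label{sec:frame}

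\subsection{Notation}
Fix a maximal torus $T$ in the negative Borel subgroup of $G$. Let $\h=\Lie T$, and
let $\QQ$ be the root lattice. The group $\cG$ is adjoint, and $\PP$ is the cocharacter
lattice of its torus $\check T$. A $W$-invariant form identifies $\Lie\check T$ with
$\h$. It extends to invariant forms $(\,,)$ on $\g$ and $\cg$. We write $\kappa$ for
the Kostant section of either algebra. In either loop group, $\mathbf I$ is the Iwahori
subgroup, $\I=\Lie\mathbf I$, and $x\mapsto\bar x$ is the projection $\I\to\h$.

Subscripts $O$, $K$ and $m$ denote arcs, loops and jets modulo $z^m$. Put
$$S=\C[\h],\qquad R=\C[\cc_O],\qquad \tilde R=R\otimes_{S^W}S.$$
Let $\delta\in S^W$ be the discriminant, and write
$\delta(a)=\delta_0+\delta_1z+\dots$ for $a\in\cc_O$. Since $\delta$ is squarefree,
$\delta_0,\delta_1$ is a regular sequence in $R$. Let $Z=\{\delta_0=\delta_1=0\}$, and
let $U$ be its complement. \emph{Generically} means after inverting $\delta_0$.

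The torus $\TT$ acts by loop rotation and by dilation of the Lie algebra. On the
Kostant section the dilation is corrected, as usual, by the principal cocharacter.
The grading shifts are denoted by $q$ and $t$. We allow rational degrees, which
replaces each category by a direct sum of copies of itself. The symbols $\Ext$ and
$\RHom$ include the sum over all shifts, and subcategories are closed under shifts.
Functors are derived, and triangulated categories carry their standard enhancements.

\subsection{The two categories}
For a parahoric subgroup $\mathbf P\supset\mathbf I$ of $G_K$ with Lie algebra $\p$,
put
$$\A(\mathbf P)=D^b\Coh^{\mathbf P\rtimes\TT}(\p).$$
This means the colimit, under pull-back, over the finite-dimensional quotients of
$\mathbf P$. Write $\A=\A(\mathbf I)$ and $\A^\sph=\A(G_O)$.

The Koszul functor sends a module $V$ to $V\otimes\C[\g_O]$, with differential given
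by the action of $\xi\g[z]$. After the usual regrading it is an equivalence
$\mathcal D\simeq\A^\sph$. Indeed, it takes the generators $L(\lambda)$ to the
generators $L(\lambda)\otimes\OO$, and on both sides their extensions are
\begin{equation}\label{eq:CE}
H^\bullet\bigl(\g[z],\g;\ \C[\g_O]\otimes L(\lambda)^*\otimes L(\mu)\bigr).
\end{equation}

For a parahoric subgroup $\mathbf P\supset\mathbf I$ of $\cG_K$, put
$$\X(\mathbf P)=\{(a,g)\in\cc_O\times\cG_K/\mathbf P\ :\ g^{-1}\cdot\kappa(a)\in\p\},$$
with its natural non-reduced structure. A \emph{piece} of $\X(\mathbf P)$ is the
preimage of a projective subscheme of $\cG_K/\mathbf P$ that is stable under $\cG_O$
and $\TT$. Every piece is pulled back from a projective scheme over some $\cc_m$, so
noetherian arguments apply to it. Coherent means finitely presented. Define
$$\B(\mathbf P)=D^b\Coh^\TT(\X(\mathbf P))=\varinjlim_Y D^b\Coh^\TT(Y),$$
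where $Y$ runs over the pieces and the transition functors are direct images. We write
$\X,\B$ when $\mathbf P=\mathbf I$, and $\X^\sph,\B^\sph$ when $\mathbf P=\cG_O$.

The function $\overline{g^{-1}\cdot\kappa(a)}$ makes $\X$ an ind-scheme over $\tilde R$.
The part $C_0$ of $\X$ over $\cG_O/\mathbf I$ is isomorphic to $\Spec\tilde R$. We write
$\one$ both for $\OO\in\A$ and for $\OO_{C_0}\in\B$.

\subsection{Reflection functors}
Let $M$ be the Levi quotient of $\mathbf P$, with Lie algebra $\m$ and Weyl group
$W_M$. Let $\tilde\m\to\m$ be the Grothendieck--Springer map. Both projections
$$p:\I/\mathbf I\to\p/\mathbf P,\qquad p:\X\to\X(\mathbf P)$$
are base changes of $\tilde\m/M\to\m/M$. The first base change is flat. The next lemma
deals with the second.

\begin{lemma}\label{lem:smooth}
The map $\X(\mathbf P)\to\m/M$ is formally smooth. The category $\B$ is the colimit of
the categories $D^b\Coh^\TT(Y\times^{L}_{\m/M}\tilde\m/M)$, where $Y$ runs over the
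pieces of $\X(\mathbf P)$.
\end{lemma}
\begin{proof}
An $A$-point of $\X(\mathbf P)$ is an $A$-point of $\p/\mathbf P$, together with a lift
of the induced map $\Spec A((z))\to\cg/\cG$ along $\kappa:\cc\to\cg/\cG$. By Kostant's
theorem $\kappa$ is smooth and affine. This gives the first claim.

Let $\Spec A$ be an affine open subset of the $M$-torsor over $Y$. Write
$A=F/\mathfrak a$, with $F$ polynomial over $\C[\m]$ and $\mathfrak a$ finitely
generated. By the Artin--Rees lemma, the map
$\Tor^\m_i(F/\mathfrak a^k,\OO_{\tilde\m})\to\Tor^\m_i(A,\OO_{\tilde\m})$ is zero for
$i>0$ and $k\gg0$. By formal smoothness, $\Spec F/\mathfrak a^k$ maps over $\m$ to the
torsor over a larger piece. So the higher Tor sheaves form pro-zero systems as $Y$
grows. Their degrees are bounded. Hence the derived and the ordinary fibre products
define the same ind-scheme.
\end{proof}

Therefore identities between kernels on $\tilde\m\times_\m\tilde\m$ hold in both $\A$
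and $\B$. We use the following ones. For the first three see \cite{BR}, especially
Theorem 1.3.2 and Lemma 1.5.1.

\begin{enumerate}
\item[(R1)] The functor $p^*$ is left adjoint to $p_*$. Up to a power of $t$ it is also
right adjoint. Moreover $p_*p^*=S\otimes_{S^{W_M}}(-)$.
\item[(R2)] For a minimal parahoric $\mathbf P_s$ put $\Xi_s=p^*p_*$. There are
triangles
$$t\,\mathrm{Id}\to\Xi_s\to T_s,\qquad T'_s\to\Xi_s\to\mathrm{Id},$$
where $T_s$ is invertible and $T'_s=tT_s^{-1}$. The composite
$t\,\mathrm{Id}\to\mathrm{Id}$ is multiplication by the root $\alpha_s\in S$. Also
$T_sp^*=p^*$ and $p_*T_s=p_*$.
\item[(R3)] The $T_s$ satisfy the braid relations. Let $\mathcal L$ be the twist by a
character, of degree $d$ along $\mathbf P_s/\mathbf I$. Up to powers of $t$, we have
$T_s\mathcal L=\mathcal LT_s$ if $d=0$, and $T_s\,s(\mathcal L)\,T_s=\mathcal L$ if $d=1$.
\item[(R4)] For the spherical parahoric, $p^*p_*$ is a direct summand of
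$\Xi_{s_1}\cdots\Xi_{s_n}$, where $s_1\cdots s_n$ is a reduced word for the longest
element of $W$.
\end{enumerate}
To see (R4), map the iterated derived fibre product which defines
$\Xi_{s_1}\cdots\Xi_{s_n}$ to $\tilde\m\times_\m\tilde\m$, and call this map $f$. Both
dualizing complexes are trivial, with the same shift, so there is a trace
$f_*\OO\to\OO$. The composite $\OO\to f_*\OO\to\OO$ has degree zero and is therefore a
constant. It is nonzero, because $f$ is an isomorphism over pairs of opposite flags.

\subsection{Exact subcategories and quotients}
Let $\E$ be a full subcategory of one of our categories $\mathcal C$. Suppose that it
is closed under extensions and summands and has no negative Ext groups. Then $\E$ is an
exact category, and the following facts are standard.
\begin{enumerate}
\item[(E1)] Exact functors from $\E$ to a stable category, and morphisms between them,
extend uniquely to $D^b(\E)$; see \cite{Kl}.
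\item[(E2)] On objects of $\E$, the functor $D^b(\E)\to\mathcal C$ is bijective on
$\Ext^{\le1}$ and injective on $\Ext^2$.
\item[(E3)] This functor is an equivalence if $\E$ generates $\mathcal C$ and every class
in $\Ext_{\mathcal C}^{>0}(E,E')$, for $E,E'\in\E$, is killed by an admissible
monomorphism $E'\to E''$.
\end{enumerate}
For a thick subcategory $\mathcal C'\subset\mathcal C$ we also have \cite{Dr}
\begin{equation}\label{eq:quot}
\RHom_{\mathcal C/\mathcal C'}(E,F)=
\Cone\bigl(\RHom(-,F)\otimes^L_{\mathcal C'}\RHom(E,-)\to\RHom(E,F)\bigr).
\end{equation}

\section{The category of supercurrents}\label{sec:A}

\subsection{The double affine braid group}
In this subsection and the next, isomorphisms are understood up to powers of $t$.
Let $X^\lambda$ be the twist by $\OO(\lambda)=\OO\otimes\C_\lambda$. Consider also the
functors $T_s$ for the simple reflections of $G_K$, and the automorphisms of
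$\I/\mathbf I$ coming from the normalizer of $\mathbf I$ in the adjoint loop group.
By (R3) they satisfy the defining relations of the double affine braid group
\cite[\S3.4]{Mac}. The functors of the last two kinds fix $\one$, and Cherednik's
commuting elements $Y^\mu$ are words in them and their inverses.

Cherednik's duality theorem \cite[(3.5.1)]{Mac} exchanges $X$ and $Y$. It gives the
following.
\begin{enumerate}
\item[(D1)] The $T_s$ with $s\in W$ and the $X^\lambda$ generate an action of the braid
group of $\cW=W\ltimes\PP$, the extended affine Weyl group of $\cG$. Denote the standard
lifts by $T_w$. For dominant $\lambda$ we have $X^\lambda=T_\lambda$. In general,
$X^\lambda$ is obtained from any reduced word for $T_\lambda$ by inverting some letters.
\item[(D2)] Let $\mu$ be an affine function on $\PP$ whose linear part is a coweight.
Constants act by $Y^c=q^{\pm c}$, with a fixed sign. If $\omega\in\cW$ has length zero,
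then $Y^\mu T_\omega=T_\omega Y^{\omega^{-1}\mu}$. Let $s\in\cW$ be a simple reflection,
and suppose that the linear part of $\mu$ is $0$ or $\pm1$ on the root of $G$ attached
to $s$. Then $Y^\mu T_s^{\epsilon}=T_s^{\epsilon'}Y^{s\mu}$ for suitable signs
$\epsilon,\epsilon'$.
\end{enumerate}
From now on $s$ denotes a simple reflection of $\cW$, and $\omega$ an element of length
zero. For the affine reflection $s_0$ we can write $T_{s_0}=bT_sb^{-1}$, with $s\in W$
and $b$ in the braid group of $\cW$. Indeed, the affine node either meets a simple edge
or is moved by some $\omega$. Put $\Xi_{s_0}=b\,\Xi_sb^{-1}$. Then all the $\Xi_s$ are
self-adjoint, fit into the triangles of (R2), and satisfy $\Xi_sT_s=\Xi_s$.

\subsection{The filtration by weights}
Give $\PP=\cW/W$ the Bruhat order $\preceq$. An \emph{ideal} is a finite lower set.
Put $\nabla_\lambda=T_w\one$ for $\lambda=wW$. For an ideal $\Sigma$, let $\A_\Sigma$ be
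the thick subcategory generated by the $\nabla_\lambda$ with $\lambda\in\Sigma$.

By (R2), the object $\Xi_s\nabla_\nu$ is an extension of $\nabla_\nu$ and
$\nabla_{s\nu}$, in some order. So $\Xi_s$ and $T_s^{\pm1}$ preserve $\A_\Sigma$ when
$s\Sigma=\Sigma$. If $s\lambda\succ\lambda$, then
\begin{equation}\label{eq:step}
\Gamma=\{\nu:\nu\preceq s\lambda\}\quad\text{and}\quad
\Sigma=\Gamma\setminus\{\lambda,s\lambda\}
\end{equation}
are $s$-stable ideals. In this case $\Xi_s\nabla_\lambda$ and
$T_s^{\pm1}\nabla_\lambda$ are all isomorphic to $\nabla_{s\lambda}$ modulo
$\A_{\prec s\lambda}$.

\begin{lemma}\label{lem:Y}
\begin{enumerate}
\item[(a)] Modulo $\A_{\prec\lambda}$ we have $\OO(\lambda)\simeq\nabla_\lambda$. So
$\A_\Sigma$ is generated by the $\OO(\lambda)$ with $\lambda\in\Sigma$, and these
subcategories exhaust $\A$.
\item[(b)] Each $Y^\mu$ preserves each $\A_\Sigma$. Modulo $\A_{\prec\lambda}$ we have
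$Y^\mu\nabla_\lambda\simeq q^{\pm\mu(\lambda)}\nabla_\lambda$.
\item[(c)] The spaces $\Ext^\bullet_{\A/\A_\Sigma}(E,F)$ have finite-dimensional
bigraded components. Both of their gradings are bounded below.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from (D1) and the preceding paragraph.

For (b), use induction on the length of $\lambda$. For each $s$, the functions $\mu$
allowed in (D2) generate the group of all $\mu$. For such $\mu$, the relation in (D2)
passes from $\lambda$ to $s\lambda$.

In (c) we may assume that $E$ and $F$ are line bundles. The complexes of morphisms
between line bundles are the weight spaces of
$\Lambda^\bullet(\I/\h)^*\otimes\C[\I]$. This algebra has generators of nonnegative
bidegree, finitely many in each bidegree. The weights of the generators of bidegree
$(0,0)$ lie in an open half-space. So only finitely many sequences of nonconstant
monomials have a given total weight and bidegree. Now compute \eqref{eq:quot} by the
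reduced bar complex.
\end{proof}

\subsection{Restriction to the Kostant section}
Let $J\to\cc$ be the regular centralizer of $G$ \cite[\S2]{Ngo}. It is a smooth
commutative group scheme with $\Lie J=T^*\cc$. The centre of $G$ meets every component
of every fibre, because Levi subgroups of an adjoint group have connected centre.
There is a homomorphism $J\times_\cc\h\to T\times\h$, which is generically an
isomorphism.

Let $\Sg$ be the exact category of graded $J_O$-modules that are free of finite rank
over $\tilde R$. The group $\cW$ acts on $\Sg$ without changing the underlying
$R$-modules: $W$ twists the action of $S$, and $\PP$ twists by characters of $T$. Put
\begin{equation}\label{eq:Bs}
B_sN=\{(n,n')\in N\oplus sN\ :\ n-n'\in\alpha_sN\}.
\end{equation}
This comes with maps $tN\to B_sN\to N$, given by $n\mapsto(\alpha_sn,0)$ and
$(n,n')\mapsto n$. As a module, $B_sN=S\otimes_{S^s}N$.

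The part of $\I/\mathbf I$ over $\g^{\mathrm{reg}}$ is the classifying stack of $J_O$
over $\tilde R$. Let $\V$ be restriction to this part. Up to powers of $t$, it
intertwines the braid group action with the action of $\cW$. For $s\in W$ it
intertwines $\Xi_s$ with $B_s$, together with the two structure maps. By conjugation
the same holds for $s_0$.

A \emph{Bott--Samelson object} is a shift of a word in the $\Xi_s$ and $T_\omega$
applied to $\one$. Let $\E_\A$ be the closure of these objects under extensions and
summands.

\begin{proposition}\label{prop:A}
The category $\E_\A$ has no negative Ext groups. The functor $\V:\E_\A\to\Sg$ is
bijective on $\Hom$ and $\Ext^1$. The category $\E_\A$ contains all
$L(\lambda)\otimes\OO$, and $D^b(\E_\A)\simeq\A$.
\end{proposition}
\begin{proof}
Let $p$ be the spherical projection. All our words are defined on $\tilde\g/G$ and are
linear over $\g/G$. For Bott--Samelson objects $E,E'$, consider the complex
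$H(E,E')=p_*\mathcal Hom(E,E')$ on $\g$.

By adjunction it equals $p_*E''$ for a third Bott--Samelson object. So it is an
iterated extension of shifts of objects $p_*T_w\one$. Such an object depends only on
$WwW$, hence equals $p_*\OO(\lambda)$ with $\lambda$ dominant. This is a sheaf by the
Grauert--Riemenschneider theorem, since $\OO(\lambda)$ is globally generated and
$\tilde\g$ has trivial canonical bundle. The dual of $H(E,E')$ is a grading shift of
$H(E',E)$, which is also a sheaf. Therefore $H(E,E')$ is a vector bundle.

The complement of $\g^{\mathrm{reg}}$ has codimension three. So the cone of
$\RHom(E,E')\to\RHom_{J_O}(\V E,\V E')$ lies in degrees $\ge2$. This property passes to
extensions and summands, which proves the first two claims.

Bott--Samelson objects generate $D^b\Coh(\tilde\g/G)$, as in Lemma~\ref{lem:Y}(a). So
their direct images generate $D^b\Coh(\g/G)$. These direct images are sums of shifts of
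bundles $L(\lambda)\otimes\OO$, so every $\lambda$ occurs. By (R4),
$L(\lambda)\otimes\OO\in\E_\A$. Our functors commute with tensoring by
finite-dimensional $G_O$-modules, so $\E_\A$ is stable under such tensoring. Finally,
$$\Ext^{i}(E,E'\otimes\C[G_O])=H^{i}(\g_O,H(E,E'))=0\qquad(i>0),$$
first for Bott--Samelson objects and then for all of $\E_\A$. Hence every class is
killed by $E'\to E'\otimes V$, for some finite-dimensional submodule
$\C\subset V\subset\C[G_O]$. Apply (E3).
\end{proof}

\section{The universal affine Springer fibre}\label{sec:B}

On $\B$ all the $\Xi_s$ are given directly by (R2). The functor $T_\omega$ comes from
the right action of the normalizer of $\mathbf I$. Define Bott--Samelson objects and
$\E_\B$ as before. Our goal is an analogue of Proposition~\ref{prop:A}.

\subsection{Fibres in codimension at most one}
A section $\eta$ of $\Lie J_O$ is an $O$-linear combination of differentials of
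invariant polynomials. Evaluating them at $\kappa(a)\in\cg_O$, we regard $\eta$ as an
element of the centralizer of $\kappa(a)$. If $g^{-1}\cdot\kappa(a)$ lies in a parahoric
subalgebra, then so does $g^{-1}\cdot\eta$. Hence
$$H_\eta(a,g)=\Res\,(\eta,\,dg\,g^{-1})$$
is a well-defined function on $\X^\sph$, and so on $\X$. It is unchanged if $\kappa(a)$,
$\eta$ and $g$ are all translated by an element of $\cG_O$. We also have the
idempotents of the components of $\cG_K/\mathbf I$, indexed by $\PP/\QQ$.

\begin{lemma}\label{lem:U}
Over $U$ we have $\X^\sph=\check J_K/\check J_O$ and $\X=\X^\sph\times_\cc\h$, where
$\check J$ is the regular centralizer of $\cG$. Over $U$, every piece of $\X$ is finite,
and its structure sheaf is generated over $\tilde R$ by the $H_\eta$ and the
idempotents.
\end{lemma}
\begin{proof}
The hypersurface $\delta=0$ in $\cg$ is singular at every irregular element. So an arc
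in $\cg_O$ lying over $U$ is regular. This gives the first claim.

Pieces are proper, so the rest can be checked on geometric fibres. The $H_\eta$ and the
component map form a homomorphism on $\check J_K/\check J_O$. It suffices to show that
it is injective on the Lie algebra and on points.

Suppose that $\delta(a)$ has order one. Conjugate $\kappa(a)$ by $\cG_O$ into a Levi
subalgebra $\mathfrak z\oplus\mathfrak{sl}_2$, with simple coroot $\alpha\in\QQ$. The
centralizer becomes $\mathfrak z_O\oplus Oy$, where $y\in(\mathfrak{sl}_2)_O$ and
$(y,y)=z$. For $h,h'\in\mathfrak z$ we have
$$\Res(z^kh,d(z^{-l}h'))=-l\,\delta_{k,l}\,(h,h'),\qquad
\Res(z^ky,d(z^{-l}y))=(\tfrac12-l)\,\delta_{k,l-1}.$$
This proves injectivity on the Lie algebra.

The ring $O[y]$ is a discrete valuation ring, so the affine Springer fibre of $y$ for
$SL_2$ has one point. Hence the group of points embeds into the fundamental group
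$\PP/\Z\alpha$ of the Levi. The functions $H_h$ with $h\in\mathfrak z$ detect this group
modulo torsion. The component map detects the torsion, since
$\QQ\cap\mathbb Q\alpha=\Z\alpha$. If $\delta(a)$ is a unit, the same argument applies
without the factor $\mathfrak{sl}_2$.
\end{proof}

Generically $J_O=T_O$ over $\tilde R$, and $\X$ is the product of the base with
$$\check T_K/\check T_O=\PP\times\check T_-,$$
where $\check T_-$ is the formal group of $z^{-1}\h[z^{-1}]$. So, generically, coherent
sheaves on $\X$ are the same as $J_O$-modules. Here $\eta$ acts by $\pm H_\eta$, and the
centre of $G$ acts on the component $\nu$ by the character $\pm\nu$. This is
Contou-Carr\`ere duality.

Generically $\cW$ also acts on $\X$ from the right, and $s$ is the deck involution of
$\X\to\X(\mathbf P_s)$. The subgroup $W$ preserves the $H_\eta$ for $\eta$ defined over
$R$. Translations change them by characters. We fix the sign above so that this action
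of $\cW$, with its simple reflections, agrees with the action on $\Sg$.

\begin{lemma}\label{lem:int}
Consider a generic $J_O$-module and a locally free lattice in it, over an open subset
of $\Spec\tilde R$. If the lattice is stable under $\Lie J_O$ and the centre of $G$,
then it is stable under $J_O$.
\end{lemma}
\begin{proof}
A matrix coefficient is a function on a smooth jet group scheme, with possible poles
along $\delta_0=0$. Its Taylor expansions along the central sections are regular. Every
component of the divisor $\delta_0=0$ contains a central section over the corresponding
hyperplane. So there are no poles.
\end{proof}

Together, Lemmas~\ref{lem:U} and~\ref{lem:int} give the following.

\begin{corollary}\label{cor:U}
Over $U$, direct image is an exact equivalence from coherent sheaves on $\X$ that are
locally free over $\tilde R$ to $J_O$-modules that are locally free of finite rank
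over $\tilde R$.
\end{corollary}

\subsection{Cells}\label{sec:cells}
For $\lambda=wW$, let $C_\lambda\subset\X$ be the preimage of the orbit
$\cG_Ow^{-1}\mathbf I/\mathbf I$. For an ideal $\Sigma$, the union $\X_\Sigma$ of its
cells is closed. Let $\B_\Sigma$ consist of the complexes supported on $\X_\Sigma$. Then
$\B/\B_\Sigma=D^b\Coh^\TT(\X\setminus\X_\Sigma)$. For dominant $\lambda$, the image of
the same orbit in $\cG_K/\cG_O$ defines $C^\sph_\lambda\subset\X^\sph$, and its closure
defines $\X^\sph_{\le\lambda}$.

\begin{lemma}\label{lem:cell}
For $m\gg0$, each $C_\lambda$ and $C_\lambda^\sph$ is pulled back from an affine space
over $\cc_m$, of dimension $\dim\cc_m$. The torus $\TT$ acts on this space linearly, and
a cocharacter contracts it to a point. The map $C_\lambda\to\h$ is smooth.
\end{lemma}
\begin{proof}
Write the orbit as $\cG_m/H$. At level $m$ the cell is
$\cc_m\times_{\cg_m/\cG_m}(\Lie H)/H$. It is smooth over $(\Lie H)/H$, of relative
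dimension $\dim\cc_m$. This gives smoothness, the dimension and the last claim.

For $n\gg0$, the cocharacter $(q,t)=(\tau^n,\tau)$ contracts $\cc_m$ to $0$, and
contracts the orbit into a partial flag variety of $\cG$. There the regular nilpotent
$\kappa(0)$ fixes only one point. A smooth variety that is contracted to a point is
equivariantly an affine space.
\end{proof}

Now suppose that $s\lambda\succ\lambda$, and take $\Sigma$ from \eqref{eq:step}. Until
the end of this subsection we remove $\X_\Sigma$ from $\X$, and its image from
$\X(\mathbf P_s)$. The orbit of $\lambda$ maps isomorphically onto its image in
$\cG_K/\mathbf P_s$. So $C=C_\lambda=\Spec A$ is a closed cell in both $\X$ and
$\X(\mathbf P_s)$.

\begin{lemma}\label{lem:tube}
Let $\mathcal Y$ be $\X$ or $\X(\mathbf P_s)$. The normal module $N$ of $C$ in
$\mathcal Y$ is free over $A$, and
$\Ext^\bullet_{\mathcal Y}(\OO_C,\OO_C)=\Lambda_A^\bullet N$.
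\end{lemma}
\begin{proof}
Let $\mathcal I_Y$ be the ideal of $C$ in a piece $Y$. The functor
$F\mapsto\varinjlim_Y\Hom_A(\mathcal I_Y/\mathcal I_Y^2,F)$ commutes with direct sums.
It is exact, because $\mathcal Y$ and $C$ are formally smooth. So it equals
$N\otimes_AF$ with $N$ flat. The module $N$ embeds into the pull-back of the normal
module of the orbit. Hence it is bounded below for the grading given by the contracting
cocharacter, and therefore free.

Let $\hat N=C\times\hat{\mathbb A}^\infty$ be the completion of the normal bundle along
$C$. Formal smoothness lets us extend the identification of first neighbourhoods, step
by step, to a map from $\hat N$ to the completion of $\mathcal Y$ along $C$.

This map is an isomorphism. Indeed, consider points that lie in $C$ modulo a nilpotent
ideal $\mathfrak n$. On both sides, the lifts from $\mathfrak n^k$ to
$\mathfrak n^{k+1}$ form nonempty torsors under the same tangent module, with
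coefficients in $\mathfrak n^k/\mathfrak n^{k+1}$. The Ext algebra can be computed in
the completion, where Koszul resolutions give $\Lambda^\bullet N$.
\end{proof}

\begin{proposition}\label{prop:wall}
\begin{enumerate}
\item[(a)] Away from $C$, the object $T_s\OO_C$ equals $\OO_{C_{s\lambda}}$.
\item[(b)] The modules $\Ext^\bullet(T_s\OO_C,\OO_C)$ and
$\Ext^\bullet(T'_s\OO_C,\OO_C)$ over $\Ext^\bullet(\OO_C,\OO_C)$ are nonzero, and are
generated in cohomological degree one. They differ by a nontrivial shift of the
bigrading.
\end{enumerate}
\end{proposition}
\begin{proof}
The scheme $p^{-1}p(C)$ is the zero scheme of a vertical vector field on a
$\mathbb P^1$-bundle over $C$. This field vanishes on the section $C$. In a homogeneous
fibre coordinate $v$ that vanishes on $C$, it is a multiple of
$v(\alpha_s-\beta v)\partial_v$ by a nonzero constant, for some $\beta\in A$. The weight
of $v$ is nontrivial, since its $t$-degree is the height of a root.

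So $p^{-1}p(C)$ is a divisor $C+C'$, where $C'\setminus C=C_{s\lambda}$. By (R2),
$$T_s\OO_C=\OO_{C'},\qquad T'_s\OO_C=\OO_{C'}(-C).$$
This proves (a). Near $C$ these two sheaves are identified by $v$, which gives the shift
in (b).

Let $N$ and $N'$ be the normal modules of $C$ in $\X$ and $\X(\mathbf P_s)$. The map
$N\to N'$ is generically bijective, hence injective. By Lemma~\ref{lem:smooth}, its
cokernel is that of the differential of $\tilde\m\to\m$, namely $A/\alpha_s$. Apply
$\Ext(-,\OO_C)$ to the triangle $T'_s\OO_C\to\Xi_s\OO_C\to\OO_C$. Adjunction and
Lemma~\ref{lem:tube} give
$$\Ext^i(T'_s\OO_C,\OO_C)=\Lambda^iN'/\Lambda^iN.$$
Since $N'/N$ is cyclic and nonzero, this is a nonzero module generated over
$\Lambda^\bullet N$ by one element of degree one.
\end{proof}

\subsection{A vanishing theorem}

\begin{proposition}\label{prop:van}
Bott--Samelson objects of $\B$ have no cohomology sheaves in positive degrees.
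\end{proposition}
\begin{proof}
The automorphisms $T_\omega$ permute the $\Xi_s$, so it suffices to treat
$\Xi_{s_l}\cdots\Xi_{s_1}\one$. Let $\mathbb X$ be the space of chains
$(\I_0,\dots,\I_l)$ of Iwahori subalgebras in which $\I_{j-1}$ and $\I_j$ are equal or in
position $s_j$. Let $\partial=\bigcup\partial_j$, where
$\partial_j=\{\I_{j-1}=\I_j\}$. Let $f$ send a chain to $(\I_0,\I_l)$. Fixing $\I_0$
gives a Bott--Samelson variety $X$, and fixing $\I_l$ gives the reversed one, $X'$.

By base change, our object is the direct image of the structure sheaf of a derived
scheme. This is the zero scheme of the vector field $\kappa(a)$ on the $X$-bundle over
$C_0$. Its Koszul complex has terms $\Omega^k_X[k]$. So it suffices to prove
\begin{equation}\label{eq:van}
R^if_*\Omega^k_X=0\quad\text{for }i>k.
\end{equation}

\emph{Step 1: a duality.} Let $\mathcal T$ and $\mathcal T'$ be the bundles on
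$\mathbb X$ of vector fields that are logarithmic along $\partial$ and fix $\I_0$,
respectively $\I_l$. We claim that $\mathcal T^*\simeq\mathcal T'$.

The intersection $\I_{j-1}\cap\I_j$ extends across $\partial_j$ to a bundle
$\mathfrak z_j$, of corank one in both $\I_{j-1}$ and $\I_j$. On $\partial_j$ it is
$\{x:\alpha_{s_j}(\bar x)=0\}$. Its two projections to $\h$ differ by $s_j$. All this is
a computation in $\mathfrak{sl}_2$.

A section of $\I_i$ moves the tail $(\I_{i+1},\dots,\I_l)$, and so defines a section of
$\mathcal T$. The quotient $\I_{j-1}/\mathfrak z_j$ is the logarithmic tangent line of
the $j$-th $\mathbb P^1$. Therefore
$$\mathcal T=\operatorname{coker}\Bigl(\bigoplus_{j=1}^l\mathfrak z_j\to
\bigoplus_{i=0}^{l-1}\I_i\Bigr),\qquad
\mathcal T'=\operatorname{coker}\Bigl(\bigoplus_{j=1}^l\mathfrak z_j\to
\bigoplus_{i=1}^{l}\I_i\Bigr).$$
Here $\mathfrak z_j$ maps by the difference of its two inclusions, and an inclusion into
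a missing summand is omitted.

Let $(\,,)_0$ be the constant term of the invariant form. For $x\in\I_i$ and $y\in\I_j$,
put
$$\{x,y\}=\begin{cases}(x,y)_0-(s_j\cdots s_{i+1}\bar x,\ \bar y),&i\le j,\\
0,&i\ge j.\end{cases}$$
The two formulas agree for $i=j$. It follows that the relations $\mathfrak z_j$ are
respected in both arguments, so $\{\,,\}$ descends to $\mathcal T\otimes\mathcal T'$.

This pairing is triangular. Its $j$-th diagonal entry pairs $\I_{j-1}/\mathfrak z_j$ with
$\I_j/\mathfrak z_j$. Off $\partial_j$ it is the pairing of two opposite root vectors.
On $\partial_j$ it is $(\bar x-s_j\bar x,\bar y)$, a nonzero multiple of
$\alpha_{s_j}(\bar x)\alpha_{s_j}(\bar y)$. So the pairing is perfect.

\emph{Step 2: logarithmic vanishing.} Let $V$ be smooth and projective of dimension
$n$. Let $\partial$ be a simple normal crossing divisor with affine complement, and let
$\mathcal L$ be a globally generated line bundle. Then
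$$H^i(V,\Omega^r(\log\partial)\otimes\mathcal L)=0\quad\text{for }i+r>n.$$
To recall the proof, take a general $H\in|\mathcal L|$ and use the sequence
$$0\to\Omega^r(\log(\partial+H))\to\Omega^r(\log\partial)\otimes\mathcal L\to
\Omega_H^r(\log\partial)\otimes\mathcal L\to0.$$
The first term satisfies the vanishing by Deligne's degeneration theorem, because
$V\setminus(\partial\cup H)$ is affine. The third satisfies it by induction on $n$.

Since $X'\setminus\partial=\mathbb A^l$, we get
$R^if_*\Omega_{X'}^{l-k}(\log\partial)=0$ for $i>k$. Now
$$\Lambda^k\mathcal T'|_{X'}=\Omega_{X'}^{l-k}(\log\partial)\otimes
\omega_{X'}(\partial)^{-1},$$
and $\omega_{X'}(\partial)$ is a pull-back under $f$ \cite[Proposition 8.1.2]{Ku}. So
$R^if_*\Lambda^k\mathcal T'=0$ for $i>k$ when $\I_l$ is fixed. This sheaf is
$\cG_K$-equivariant, so it also vanishes when $\I_0$ is fixed. By Step 1,
$R^if_*\Omega_X^k(\log\partial)=0$ for $i>k$.

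\emph{Step 3.} The quotient $\Omega^k_X(\log\partial)/\Omega^k_X$ is filtered by the
sheaves of $(k-j)$-forms on the $j$-fold intersections of components of $\partial$,
where $j\ge1$. These intersections are the Bott--Samelson varieties of shorter words.
By induction on $l$, the quotient has $R^if_*=0$ for $i>k-1$. Together with Step 2 this
gives \eqref{eq:van}.
\end{proof}

\subsection{Fibres in codimension two}

\begin{lemma}\label{lem:node}
Let $\mathcal F$ be the fibre of $\X\to\Spec\tilde R$ at a geometric point over a generic
point of $Z$. Every closed subscheme $Y\subset\mathcal F$ of finite type has
$\dim Y\le1$ and $H^1(Y,\OO_Y)=0$.
\end{lemma}
\begin{proof}
Suppose first that $a(0)$ is a singular point of the discriminant. Then our component
of $Z$ is the preimage of a subvariety of codimension two in $\cc$. By
Lemma~\ref{lem:cell}, its preimage in any cell has codimension two. So each cell has
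finite fibre, and we are done.

Otherwise $\delta(a)$ has order two, and $\kappa(a)$ is conjugate over $K$ to some
$h\in\h_O$. One pair of roots $\pm\alpha$ vanishes on $h$ to order one, and all other
roots take unit values. The reduced fibre consists of chains of projective lines
\cite{GKM}, but we need its scheme structure.

The differentials of invariant polynomials at $h$ have determinant of order one. So
they span $\mathfrak j=\{\eta\in\h_O:\alpha(\eta)(0)=0\}$ over $O$. Hence, for some
$u\in W$,
$$\mathcal F=\{g\ :\ g^{-1}\cdot\eta\in\I\text{ and }
\overline{g^{-1}\cdot\eta}=u\,\eta(0)\text{ for all }\eta\in\mathfrak j\}.$$
This is stable under $\check T$, loop rotation and $\check T_-$.

The functions $H_\eta$ with $\eta\in z^k\h$ and $k>0$ have nonzero weight under loop
rotation. So they are nilpotent on $Y$, and almost all of them vanish there. They define
a $\check T_-$-equivariant map $\mathcal F\to\check T_-$. Therefore
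$\mathcal F=\check T_-\times F$, where $F$ is the fibre over the identity.

Let $w\in F$ be a torus fixed point. The tangent space $T_wF$ is spanned by two root
vectors $e_\pm$, in the directions $\pm\alpha$. They are the ones with
$e_\pm\notin w\cdot\I$ and $ze_\pm\in w\cdot\I$. Their weights are linearly independent,
and $0\ne[e_+,e_-]\in z^{-1}\h$.

The standard chart at $w$ is contracted to $w$. So the corresponding coordinates
$x_\pm$ generate the functions on $F$ in this chart. Take $\eta=z\alpha^\vee$. The
equation $\overline{g^{-1}\cdot\eta}=0$ has the weight of $x_+x_-$, and its quadratic
term is a nonzero multiple of $x_+x_-$. Thus $x_+x_-=0$ on $F$. Both root curves through
$w$ lie in $F$. So $F$ is a disjoint union of reduced nodal chains of projective lines.

Now $Y$ is closed in the product of a finite scheme and finitely many finite chains.
Both claims follow.
\end{proof}

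By (R1) we have $R\Gamma(\Xi_s\M)=S\otimes_{S^s}R\Gamma(\M)$. So for $\M\in\E_\B$ the
complex $R\Gamma(\M)$ is a free $\tilde R$-module of finite rank, in degree zero. We
denote it by $\V\M$.

\begin{proposition}\label{prop:gen}
Let $\M$ be a Bott--Samelson object. Over the local ring of a generic point of $Z$, the
sheaf $H^0(\M)$ is generated by $\V\M$.
\end{proposition}
\begin{proof}
Work over this local ring. By Lemmas~\ref{lem:U} and~\ref{lem:node}, every piece $Y$ has
cohomological dimension at most one and satisfies $H^1(Y,\OO_Y)=0$. It is finite away
from the closed point.

By Proposition~\ref{prop:van}, the sheaf $H^0(\M)$ has no first cohomology, and $\V\M$
surjects onto its sections. The subsheaf generated by these sections is a quotient of
$\OO_Y^n$, so it has no first cohomology either. The quotient $\mathcal Q$ by this
subsheaf thus satisfies $R\Gamma(\mathcal Q)=0$. Call such sheaves \emph{acyclic}. They
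are supported on the closed fibre and are pure of dimension one.

We claim that $\Xi_s=p^*p_*$ preserves acyclic sheaves. The cohomology sheaves of
$p_*\mathcal Q$ are acyclic, because they are supported on a curve. The sheaf
$R^1p_*\mathcal Q$ has finite support, so it vanishes. Next, $p^*$ is computed by a
two-term Koszul complex on a $\mathbb P^1$-bundle. Its terms are pure of dimension two,
while its cohomology has support of dimension at most one. So its differential is
injective. Hence $\Xi_s\mathcal Q$ is a sheaf, and it is acyclic by (R1).

By adjunction, $\Hom(\M,\mathcal Q)=\Hom(\one,\mathcal Q')$ for some acyclic sheaf
$\mathcal Q'$. This embeds into $\Gamma(\mathcal Q')=0$. But $\mathcal Q$ is a quotient
of $H^0(\M)$, so $\mathcal Q=0$.
\end{proof}

\subsection{The functor of global sections}
For $\M\in\E_\B$, the module $\V\M$ is stable under the $H_\eta$ and the idempotents.
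By Lemma~\ref{lem:int} it is an object of $\Sg$. Generically
$\Xi_s\M=\M\oplus s^*\M$, and $f\otimes n\in S\otimes_{S^s}\V\M$ corresponds to
$(fn,s(f)n)$. So $\V\Xi_s=B_s\V$, compatibly with the two maps that follow
\eqref{eq:Bs}. Similarly $\V T_\omega=\omega\V$.

\begin{proposition}\label{prop:B}
The category $\E_\B$ has no negative Ext groups. The functor $\V:\E_\B\to\Sg$ is
bijective on $\Hom$ and $\Ext^1$.
\end{proposition}
\begin{proof}
Put $H^i_Z(\M,\N)=\Ext^i(\M,R\Gamma_Z\N)$, computed in the ind-completion. We claim
that for $\M,\N\in\E_\B$,
\begin{equation}\label{eq:depth}
H_Z^i(\M,\N)=0\ \text{ for } i\le1,\qquad
H^2_Z(\M,\N)\hookrightarrow\Hom_{\tilde R}(\V\M,H^2_Z(\V\N)).
\end{equation}
This property passes to extensions and summands. If it holds for $(\Xi_s\M,\N)$, then it
holds for $(\M,\Xi_s\N)$. Indeed, if a morphism is killed by $R\Gamma$, then so is its
image under $\Xi_s$, and hence so is its adjoint. We may therefore assume that $\M$ is a
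Bott--Samelson object and $\N=\one$.

Then $R\Gamma_Z\N$ is the sheaf $H^2_Z(\tilde R)$ on $C_0$, placed in degree two. The
vanishing follows from Proposition~\ref{prop:van}. An element of $H^2_Z(\M,\one)$ is a
map of sheaves $H^0(\M)\to H^2_Z(\tilde R)$. If it kills $\V\M$, then by
Proposition~\ref{prop:gen} it vanishes at the generic points of $Z$. The module
$H^2_Z(\tilde R)=\varinjlim\tilde R/(\delta_0^n,\delta_1^n)$ has no embedded primes, so
the map is zero. This proves \eqref{eq:depth}.

By \eqref{eq:depth}, restriction to $U$ does not change $\Ext^{\le0}$. Over $U$ our
objects are sheaves, by Lemma~\ref{lem:U}. So there are no negative Ext groups, and $\V$
is fully faithful by Corollary~\ref{cor:U} and Hartogs' lemma. In particular $\V$ is
injective on $\Ext^1$.

Now take an extension of $\V\M$ by $\V\N$ in $\Sg$. By Corollary~\ref{cor:U} it defines
an extension of $\M$ by $\N$ over $U$. The obstruction to extending this class to $\X$
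lies in $H^2_Z(\M,\N)$. Its image under \eqref{eq:depth} is the obstruction for the
underlying extension of $\tilde R$-modules, which is zero. So the class extends. Its
image in $\Sg$ agrees with the given extension over $U$, and therefore everywhere.
\end{proof}

\section{The equivalence}\label{sec:main}

\subsection{The Iwahori case}

\begin{theorem}\label{thm:Iw}
There is an equivalence $\Phi:\A\to\B$ with $\Phi(\one)=\one$. It commutes with the
grading shifts, with all $\Xi_s$ and $T_s$, and, up to powers of $t$, with all
$T_\omega$. It takes $\A_\Sigma$ onto $\B_\Sigma$ for each ideal $\Sigma$. The functor
$R\Gamma\circ\Phi$ is restriction to the Kostant section.
\end{theorem}
\begin{proof}
\emph{Construction.} By Propositions~\ref{prop:A} and~\ref{prop:B}, both $\E_\A$ and
$\E_\B$ are equivalent to the same exact subcategory of $\Sg$. It is the smallest one
that contains $\tilde R$ and is closed under shifts, extensions, summands, the $B_s$ and
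the $\omega$. So (E1) gives a functor
$$\Phi:\ \A\simeq D^b(\E_\A)\simeq D^b(\E_\B)\to\B.$$
By (E1) again, $\Phi$ has the stated compatibilities with $R\Gamma$, with $T_\omega$,
and with $\Xi_s$ and its two structure maps. Hence it commutes with $T_s$ and $T_s'$.

By Proposition~\ref{prop:wall}(a) and induction, $\Phi\nabla_\lambda$ lies in
$\B_{\preceq\lambda}$ and is a shift of $\OO_{C_\lambda}$ modulo $\B_{\prec\lambda}$. By
Lemma~\ref{lem:cell}, equivariant coherent sheaves on $C_\lambda$ have finite free
resolutions. So $\Phi(\A_\Sigma)$ generates $\B_\Sigma$. It remains to prove that
$$D(E,F)=\Cone\bigl(\RHom(E,F)\to\RHom(\Phi E,\Phi F)\bigr)$$
vanishes. By (E2) we already know that
\begin{equation}\label{eq:two}
D(E,F)\text{ lies in degrees }\ge2\text{ for }E,F\in\E_\A.
\end{equation}

We show that $D=0$ on $\A_\Gamma$, by induction on the size of the ideal $\Gamma$. We use
the following consequence of \eqref{eq:quot}. Suppose that $D$ vanishes on $\A_\Sigma$,
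and that $D(E,\A_\Sigma)=0=D(\A_\Sigma,F)$. Then $D(E,F)$ can be computed from the
quotient functor $\A/\A_\Sigma\to\B/\B_\Sigma$.

\emph{Case 1: $\Gamma$ has one element.} Using $T_\omega$, we reduce to $D(\one,\one)$.
By the strong Macdonald theorem (\cite{FGT}, \cite[Theorem 2.5]{Sl}), the algebra
$\Ext_\A^\bullet(\one,\one)=H^\bullet(\I,\h;\C[\I])$ is free supercommutative, on
generators of cohomological degrees $0$ and $1$. The proof of Lemma~\ref{lem:tube}
applies to $C_0\subset\X$. So on both sides the Ext algebra is the exterior algebra of
$\Ext^1$ over $\Ext^0$. Now apply \eqref{eq:two}.

\emph{Case 2: $\Gamma$ has two distinct maximal elements $\lambda,\nu$.} Put
$\Sigma=\Gamma\setminus\{\lambda,\nu\}$. By induction and symmetry it suffices to treat
$D(\nabla_\lambda,\nabla_\nu)$, and we may compute it in the quotients.

In $\B/\B_\Sigma$ the two objects have disjoint supports, so there are no extensions.
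In $\A/\A_\Sigma$, apply $Y^\mu$ with $\mu(\lambda)\ne\mu(\nu)$. By
Lemma~\ref{lem:Y}(b), the space $\Ext^\bullet(\nabla_\lambda,\nabla_\nu)$ is isomorphic
to a shift of itself of nonzero $q$-degree. By Lemma~\ref{lem:Y}(c) it is zero.

\emph{Case 3: $\Gamma$ is as in \eqref{eq:step}.} Take $\Sigma$ from \eqref{eq:step}.
Let $E$ be the Bott--Samelson object of a reduced word for the shortest representative
of $\lambda$. Modulo $\A_\Sigma$ it is a shift of $\nabla_\lambda$. The category
$\A_\Gamma$ is generated by $\A_\Sigma$, $E$ and $T_sE$.

By induction, $D$ vanishes on the subcategory generated by $\A_\Sigma$ and $E$. The
functor $T_s$ is invertible, commutes with $\Phi$ and preserves $\A_\Sigma$. So $D$ also
vanishes on the subcategory generated by $\A_\Sigma$ and $T_sE$, and on the one generated
by $\A_\Sigma$ and $T'_sE$. Moreover, $D(E,T_sE)$ is a shift of $D(T'_sE,E)$. The
triangles of (R2) give
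$$D(T_sE,E)\simeq D(\Xi_sE,E)\simeq D(T'_sE,E).$$
It remains to show that this complex $D_0$ is zero. By \eqref{eq:two} it lies in degrees
$\ge2$.

In $\A/\A_\Sigma$ put
$$\mathsf K_\A=\Ext^\bullet(T_sE,E),\qquad\mathsf K'_\A=\Ext^\bullet(T'_sE,E).$$
Define $\mathsf K_\B$ and $\mathsf K'_\B$ in $\B/\B_\Sigma$ in the same way. The maps
$\mathsf K_\A\to\mathsf K_\B$ and $\mathsf K'_\A\to\mathsf K'_\B$ both come from maps of
complexes with cone $D_0$. So they are bijective in degree one. They are linear over
the Ext algebra of $E$, which is the same in the two quotients. By
Proposition~\ref{prop:wall}(b) they are surjective. Thus both kernels equal
$H^\bullet(D_0)[-1]$.

Take Hilbert series in $q$, $t$ and the cohomological degree. They exist by
Lemma~\ref{lem:Y}(c). If $d$ is the series of the common kernel, then
\begin{equation}\label{eq:hilb}
[\mathsf K_\A]=[\mathsf K_\B]+d,\qquad[\mathsf K'_\A]=[\mathsf K'_\B]+d.
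\end{equation}
By Proposition~\ref{prop:wall}(b), $[\mathsf K'_\B]=x[\mathsf K_\B]$ for a monomial
$x\ne1$ in $q$ and $t$.

Choose $\mu$ whose linear part is $\pm1$ on the root attached to $s$. For such $\mu$,
the relation in (D2) is the dual of $T_s\,s(\mathcal L)\,T_s=\mathcal L$, so its two
signs are opposite. Replacing $\mu$ by $s\mu$ if necessary, we get
$Y^\mu T_s=T_s^{-1}Y^{s\mu}$. Apply $Y^\mu$ to $\mathsf K_\A$ and use
Lemma~\ref{lem:Y}(b). This gives $[\mathsf K'_\A]=x'[\mathsf K_\A]$ for some monomial
$x'$.

In cohomological degree one, $d$ vanishes and $[\mathsf K_\B]$ does not. So $x'=x$.
Then \eqref{eq:hilb} gives $(1-x)d=0$. The series $d$ is bounded below, so $d=0$.
\end{proof}

\subsection{The spherical case}

\begin{theorem}\label{thm:sph}
There is an equivalence $\Phi^\sph:\A^\sph\to\B^\sph$, commuting with the grading
shifts, such that $p^*\Phi^\sph=\Phi p^*$ and $R\Gamma\circ\Phi^\sph=\kappa^*$. It
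identifies $\mathcal D_{\le\lambda}$ with the complexes supported on
$\X^\sph_{\le\lambda}$.
\end{theorem}
\begin{proof}
On both sides, (R1) shows that every object $E$ is a summand of $p_*p^*E$, and that
\begin{equation}\label{eq:desc}
\Ext^\bullet(p^*E,p^*F)=S\otimes_{S^W}\Ext^\bullet(E,F).
\end{equation}
Let $\E^\sph_\A$ consist of the objects whose pull-back lies in $\E_\A$. Define
$\E^\sph_\B$ in the same way. By (R4), these categories consist of the summands of
objects of $p_*\E_\A$ and $p_*\E_\B$.

The functors $\kappa^*$ and $R\Gamma$ send them to graded $J_O$-modules that are free
over $R$. These functors are bijective on $\Hom$ and $\Ext^1$. Indeed, by
\eqref{eq:desc} and Propositions~\ref{prop:A} and~\ref{prop:B}, they become so after the
faithfully flat extension $S^W\to S$. They have the same essential image, namely the
summands of the modules $\V E$, $E\in\E_\A$, regarded over $R$. So
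$\E_\A^\sph\simeq\E_\B^\sph$.

By Proposition~\ref{prop:A} and its proof, $\E^\sph_\A$ is the category of all
equivariant vector bundles on $\g_O$. Its derived category is $\A^\sph$. So (E1) gives
$\Phi^\sph$ and the two identities. The functor is fully faithful by \eqref{eq:desc} and
Theorem~\ref{thm:Iw}. It is essentially surjective because $p_*\E_\B$ generates
$\B^\sph$.

Let $\Sigma$ be the set of weights of $L(\lambda)$. It is an ideal, and
$\X_\Sigma=p^{-1}(\X^\sph_{\le\lambda})$. An object $E$ lies in
$\mathcal D_{\le\lambda}$ exactly when its derived fibre at $0$ has weights in $\Sigma$.
By Lemma~\ref{lem:Y}(a), this means that $p^*E\in\A_\Sigma$. The last claim now follows
from Theorem~\ref{thm:Iw}.
\end{proof}

\begin{remark}
The $\Xi_s$ preserve integrality of degrees. So, after shifting $\Phi$ by a power of $t$
on each component, both theorems hold for the $\Z^2$-graded categories.
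\end{remark}

\section{Macdonald polynomials as fixed points}\label{sec:Mac}

By Lemma~\ref{lem:cell}, each cell $C^\sph_\lambda$ contains exactly one fixed point
$(0,g_\lambda)$. It has infinite codimension, so we truncate. For $m\gg0$ put
$$y_\lambda=\{a:a\equiv0\bmod z^m\}\times\{g_\lambda\}\subset C^\sph_\lambda.$$
This is a closed finitely presented subscheme of $\X^\sph$. Let $x_1,\dots,x_n$ be the
weights of the coordinates on $C_\lambda^\sph$ at level $m$. They are monomials in $q$
and $t$. Let $\mathbb P_\lambda\in\mathcal D$ correspond to $\OO_{y_\lambda}$. We write
$\doteq$ for equality up to a sign and a monomial.

\begin{corollary}\label{cor:Mac}
The $\mathbb P_\lambda$ are bounded complexes of finite-dimensional $\g[z,\xi]$-modules.
They satisfy $\Ext^\bullet(\mathbb P_\lambda,\mathbb P_\mu)=0$ for $\lambda\ne\mu$, and
$$[\mathbb P_\lambda]\doteq\prod_{j}(1-x_j)\cdot P_\lambda(q,t).$$
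If $d_i$ are the degrees of $W$, then
$$P_\lambda(t^{\rho^\vee})\doteq
\frac{\prod_i\prod_{k=0}^{m-1}(1-q^kt^{d_i})}{\prod_j(1-x_j)}.$$
\end{corollary}
\begin{proof}
The subschemes $y_\lambda$ are disjoint, which gives the vanishing. By
Theorem~\ref{thm:sph}, $\mathbb P_\lambda$ lies in $\mathcal D_{\le\lambda}$. For
$\mu<\lambda$ it is orthogonal to $L(\mu)$, since the supports are again disjoint. The
Euler form of \eqref{eq:CE} is the Macdonald pairing \cite{Kh}. So
$[\mathbb P_\lambda]$ is a multiple of $P_\lambda$.

The Grothendieck group of $\mathcal D_{\le\lambda}/\mathcal D_{<\lambda}$ is free of rank
one over the ring of shifts. Both $s_\lambda$ and $[\OO_{C^\sph_\lambda}]$ generate it.
The Koszul resolution of $y_\lambda$ in $C^\sph_\lambda$ now gives the coefficient.

For the last formula, take characters in
$\kappa^*\mathbb P_\lambda=R\Gamma(\OO_{y_\lambda})$ and divide by the character of $R$.
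\end{proof}

Thus the principal specialization of $P_\lambda$ is the equivariant multiplicity of the
cell $C_\lambda^\sph$ over the base $\cc_O$.

\begin{example}
Let $G=SL_2$. Then $\X^\sph$ parametrizes a series $a\in O$ and a fractional ideal of
$O[y]/(y^2-a)$, up to scaling. The cell $C^\sph_n$ consists of the ideals
$(z^n,y-b(z))$, where $\deg b<n$ and $b^2\equiv a\bmod z^n$. Its coordinates are
$b_0,\dots,b_{n-1}$, of weights $q^kt$, and $a_n,a_{n+1},\dots$, of weights $q^kt^2$. The
corollary gives the classical value
$P_n(t^{1/2})\doteq(t^2;q)_n/(t;q)_n$ of the Rogers polynomial.
\end{example}

\begin{remark}
The functor $\bar\imath^{\,!}_\lambda$ of \cite{Kh} is left adjoint to the inclusion of
the complexes with weights $\le\lambda$, in a completion of $\mathcal D$. Its graded dual
is a right adjoint. In the ind-completion of $\mathcal D$, Theorem~\ref{thm:sph}
identifies the right adjoint of this inclusion with local cohomology along
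$\X^\sph_{\le\lambda}$.
\end{remark}

\end{document}
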